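\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\bL}{\underline{L}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

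\title[The theta divisor of $E_8$-bundles]{The theta divisor of $E_8$-bundles: unstable bundles and the permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a geometric definition of the canonical theta divisor $\Delta$ on the moduli stack of $E_8$-bundles over a curve: on large products of Hecke lines it is cut out by the linear span of the unstable bundles. We also find an obstruction to any analogue of Riemann's theorem for $\Delta$. On spaces of extensions where a classical theta function is an $n\times n$ determinant, the level one theta functions of $E_6$, $E_7$ and $E_8$ degenerate to the $n\times n$ permanent. As a consequence, a determinantal description of $\Delta$ of size polynomial in the genus would imply $\mathrm{VP}=\mathrm{VNP}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth connected projective curve $X$ of genus $g$ over $\CC$ and a simple, simply connected group $G$ of type $A$, $D$ or $E$, with center $Z$. The Picard group of the stack $\cM_X(G)$ of $G$-bundles on $X$ has an ample generator $\cL_G$, and the Verlinde formula (see \cite{F1}, \cite{F2}, \cite{So}) gives
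\begin{equation}\label{verlinde}
\dim H^0(\cM_X(G),\cL_G)=|Z|^g .
\end{equation}
For $\SL(r)$ and $\Spin(2r)$ one obtains members of $|\cL_G|$ as in Riemann's theorem, by asking that an associated vector bundle have a non-zero section. For $G=E_8$ the linear system consists of a single divisor $\Delta$, and Faltings \cite{F1} posed the problem of defining it geometrically. Boysal and Pauly \cite{BP} showed that $\Delta$ induces strange dualities, a list completed in \cite{Mu}, and raised the same problem for its pull-backs to $\cM_X(\SL(9))$ and $\cM_X(\Spin(16))$. In genus $0$ the divisor $\Delta$ is the locus of non-trivial bundles. In genus $1$ it is the weight one hyperplane of a weighted projective space (see \cite{FM}). We know of no earlier description in higher genus.

\bigskip

We answer the question in two ways. We first define $\Delta$ geometrically on every curve, and we then show what stands in the way of a definition as economical as Riemann's.

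Take a $G$-bundle $F$ and distinct points $x_1,\dots,x_N\in X$. At each $x_k$ choose a local coordinate $z_k$, a local frame of $F$, and a root $\beta_k$ with root vector $e_{\beta_k}$. Multiplying the frames by $\exp(t_ke_{\beta_k}/z_k)$ defines a new bundle $F(t)$. This family extends from $\CC^N$ to $C=(\PP^1)^N$. We call $C$ a {\em Hecke cube} and embed it in $\PP^{2^N-1}$ by the Segre map. Certain cubes with many points will be called {\em large} (Definition \ref{large}).

\bigskip

\noindent
{\bf Theorem 1.} Let $X$ be any smooth curve.
\begin{itemize}
\item[(i)] Every $G$-bundle lies on a large Hecke cube. For each large cube $C$, pull-back identifies $H^0(\cM_X(G),\cL_G)$ with the space of linear forms on $\PP^{2^N-1}$ which vanish at the unstable points of $C$.
\item[(ii)] For $G=E_8$ the unstable points of a large cube span a hyperplane, and this hyperplane cuts out the pull-back of $\Delta$. An $E_8$-bundle lies on $\Delta$ if and only if, on some Hecke cube containing it, it belongs to the linear span of the unstable bundles.
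\end{itemize}

\bigskip

The last criterion involves neither $\cL_G$ nor the loop algebra. It takes place, however, in a space of dimension at least exponential in $g$, whereas Riemann's condition is the vanishing of a determinant of size $O(g)$.

To explain the difference, fix a root $\beta$, a maximal torus $T$, and a $T$-bundle $F$ of degree $-n\beta$. The root $\beta$ gives a line bundle $F^\beta$ of degree $-2n$. The space $H^1(X,F^\beta)$, of dimension $N=2n+g-1$, parametrizes extensions of $F$ by the root subgroup of $\beta$. A section $\sigma$ of $\cL_G$ restricts to a form $f_{\sigma,F}$ of degree $n$ on this space. For $G=\SL(2)$ these are the extensions $0\to\eta\to V\to\eta^{-1}\to0$ with $\deg\eta=-n$. If $\eta$ is general and $\kappa$ is a theta-characteristic, the divisor $\{h^0(V\otimes\kappa)>0\}$ is given there by the $n\times n$ {\em determinant} of $H^0(\kappa\eta^{-1})\to H^1(\kappa\eta)$. For the exceptional groups its place is taken by the {\em permanent}
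$$\per_n=\sum_{\pi\in S_n}\ \prod_{j=1}^n t_{\pi(j),j}.$$

\bigskip

\noindent
{\bf Theorem 2.} Let $n\ge3$.
\begin{itemize}
\item[(i)] Let $G$ be $E_6$, $E_7$ or $E_8$ and let $g\ge(n-1)^2$, so that $N\ge n^2$. Let $\cK$ be a Zariski closed $\GL_N$-stable set of forms of degree $n$ in $N$ variables with $\per_n\notin\cK$. Then for a general curve $X$ of genus $g$ and for {\em every} non-zero section $\sigma$ of $\cL_G$, we have $f_{\sigma,F}\notin\cK$ for general $F$.
\item[(ii)] Let $G=E_8$ and $g=(n-1)^2$, so that $N=n^2$. Then $\per_n$ is a linear combination of $4n^2$ non-zero forms, each of which is, in suitable coordinates, a form $f_{\sigma,F}$ attached to a smooth curve of genus $g$.
\end{itemize}

\bigskip

Write $L(f)$ for the number of arithmetic operations needed to compute a polynomial $f$, and $\bL(f)$ for the variant which allows limits. A {\em description of size $M$} of a hypersurface presents it either as a locus where a matrix drops rank, or as a locus where a generically reduced system of equations has a solution, all data being of size at most $M$. The precise definitions are in section 2.3.

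\bigskip

\noindent
{\bf Theorem 3.} There is an absolute constant $c_0$ with the following properties. Let $n\geq 3$.
\begin{itemize}
\item[(i)] There are a smooth curve of genus $(n-1)^2$ and a Hecke cube $C$ of $E_8$-bundles on it, of dimension $n^2$, for which the following holds. Let $C'$ be $C$ or any cube obtained from $C$ by adding points, and pull $\Delta$ back to the affine part of $C'$. If every component through the origin has a description of size $M$, then $L(\per_n)\le M^{c_0}$.
\item[(ii)] Let $G$ be $E_6$, $E_7$ or $E_8$ and let $X$ be a general curve of genus $g\ge(n-1)^2$. For every divisor in $|\cL_G|$ there is a cube $C$ of dimension $2n+g-1$ for which the same holds, with the conclusion $\bL(\per_n)\le M^{c_0}$.
\end{itemize}

\bigskip

By Valiant's theorem \cite{V}, the statement $\mathrm{VP}\ne\mathrm{VNP}$ over $\CC$ means that $L(\per_n)$ is not polynomially bounded. It therefore implies that {\em $\Delta$ has no description of size polynomial in the genus}. The same follows for the two divisors of Boysal and Pauly (section 8.2). A proof of $\mathrm{VP}\ne\mathrm{VNP}$ has recently been announced \cite{O}. We have not checked it, and Theorems 1, 2 and 3 do not depend on it. The corresponding conclusion from part (ii) requires the stronger statement for $\bL$.

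\bigskip

Here is the plan of the proofs. The vertices of a large cube are $T$-bundles. Vanishing at unstable points forces the values of a linear form at these vertices to vary algebraically in each point separately. An interpolation argument then shows that they are the values of a theta function on $\Jac(X)\otimes\Lambda$, where $\Lambda$ is the root lattice. For Theorem 2 we degenerate $X$ to a grid of $n+n$ lines. The terms of the theta series are indexed by $n\times n$ matrices with entries in the weight lattice $\Lambda^*$. Exactly in type $E$, all non-zero weights have norm greater than $1$, and this makes the permutation matrices dominate.

\bigskip

For $\SL(2)$, Theorem 1 is a variant of Bertram's description of theta functions on spaces of extensions \cite{Be}. That level one sections are determined by their restriction to the torus is a form of the Frenkel--Kac theorem \cite{FK}, made geometric by Zhu \cite{Z}. Segre products of Hecke lines occur in \cite{MYZ} as general fibers of zastava spaces. The tensors of section 4 are the usual correlators of chiral bosons, see \cite{VV}. The idea of using complexity theory to rule out a geometric characterization is taken from Chan and Pak \cite{CP}.

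\section{Notation and preliminaries}

\subsection{Torus bundles}

Choose a Borel subgroup $B\supset T$, with simple roots $\alpha_i$. We normalize the invariant form by $(\beta,\beta)=2$ for every root, call $|\lambda|^2=(\lambda,\lambda)$ the norm of $\lambda$, and identify $\Lambda$ with the cocharacter lattice of $T$. The classes of $T$-bundles then form the group $\Pic(X)\otimes\Lambda$, and those of degree zero form the abelian variety
$$A=\Jac(X)\otimes\Lambda .$$
For a $T$-bundle $F$, the line bundle $F^\beta$ has degree $(\beta,\deg F)$. We write $F(\lambda x)$ for the twist of $F$ by $\cO(x)\otimes\lambda$. The induced $G$-bundle is also denoted by $F$. It is unstable if $\deg F\ne0$. The fiber of $\cL_G$ at $F$ is denoted by $\cL_F$.

\begin{lem}\label{torus}
Every section of $\cL_G$ vanishes at the $T$-bundles of non-zero degree. In degree zero, $\cL_G$ descends to a line bundle $\cL_A$ on $A$, whose class is the tensor product of the principal polarization $\theta$ of $\Jac(X)$ with the form on $\Lambda$. In particular $h^0(A,\cL_A)=|Z|^g$.
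\end{lem}

\begin{proof}
Let $h$ be the Coxeter number. Then $\cL_G^{2h}$ is the inverse determinant of cohomology of the adjoint bundle (\cite{KNR}, \cite{So}). On $T$-bundles this is $\bigotimes_\beta\det R\Gamma(F^\beta)^{-1}$. Since $\sum_\beta(\beta,\lambda)\beta=2h\lambda$, the group $T=\mathrm{Aut}(F)$ acts on $\cL_F$ by the character $-\deg F$. This gives the vanishing and the descent. The same identity computes the class $\frac1{2h}\sum_\beta\beta^*\theta$ of $\cL_A$. Finally $\Lambda$ has discriminant $|Z|$.
\end{proof}

\subsection{Hecke cubes}

For $\SL(2)$, the modification by $\exp(te_\beta/z)$ replaces the lattice $\langle v_1,v_2\rangle$ by $\langle v_1,v_2+tv_1/z\rangle$. Together with the limit $\langle v_1/z,zv_2\rangle$ at $t=\infty$, these are the lattices strictly between $\langle v_1,zv_2\rangle$ and $\langle v_1/z,v_2\rangle$. They form a projective line on which $\cL_{\SL(2)}$ has degree one. Every root $\SL(2)$ of $G$ has Dynkin index one. Hence a Hecke cube defines a morphism $C\to\cM_X(G)$, and $\cL_G$ pulls back to $\cO_C(1)=\cO(1,\dots,1)$.

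For a set $I$ of points of the cube, the {\em vertex} $I$ is given by $t_k=\infty$ for $x_k\in I$ and $t_k=0$ otherwise. A linear form $\psi\in H^0(C,\cO_C(1))$ is the same as the collection of its values $\psi_I$ at the vertices. In affine coordinates, $\psi_I$ is the coefficient of $\prod_{x_k\in I}t_k$. We call $\beta_k$ the {\em label} of $x_k$.

The cube is {\em split} if $F$ is a $T$-bundle and the frames are $T$-frames. The bundle at the vertex $I$ is then
$$F_I=F\Big(\sum_{x_k\in I}\beta_kx_k\Big).$$

Suppose that a split cube has $n$ points, all with the same label $\beta$. Intrinsically $t_k$ is a polar part in $F^\beta(x_k)|_{x_k}=(F^\beta\otimes K^{-1})_{x_k}$, where $K$ is the canonical bundle. So these cubes form a family over the complement of the diagonals in $X^n$. Comparing the value at the last vertex with the coefficient of $t_1\cdots t_n$ gives an isomorphism of line bundles over this complement,
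\begin{equation}\label{top}
\cL_{F(\beta x_1+\dots+\beta x_n)}\ \cong\ \cL_F\otimes\bigotimes_{k=1}^n(K\otimes F^{-\beta})_{x_k}.
\end{equation}
For finite $t$, the bundle $F(t)$ is the extension of $F$ whose class in $H^1(X,F^\beta)$ is the coboundary of the polar parts $t_k$. Under Serre duality, the coboundary at $x_k$ is evaluation at $x_k$ on $H^0(X,K\otimes F^{-\beta})$.

Choosing points whose coboundaries form a basis, we identify $H^1(X,F^\beta)$ with the affine part of a split cube. If $\deg F=-n\beta$, only vertices with $|I|=n$ have degree zero. By Lemma \ref{torus} the restriction $f_{\sigma,F}$ of a section $\sigma$ is then homogeneous of degree $n$.

\subsection{Complexity}

The complexity $L(f)$ of a polynomial $f$ is the least number of additions, subtractions and multiplications needed to obtain it from the variables and arbitrary complex constants. One has $\bL(f)\le r$ if $f$ lies in the Zariski closure of $\{L\le r\}$. We use three standard facts (see \cite{BCS}, \cite{Bu}).
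\begin{itemize}
\item The $M\times M$ determinant has complexity polynomial in $M$.
\item The part of degree at most $d$ of $f$ has complexity $O(d^2L(f))$.
\item (Kaltofen \cite{Ka}) Every factor of a non-zero polynomial $f$ has complexity bounded by a fixed polynomial in $L(f)$, $\deg f$ and the number of variables.
\end{itemize}

\begin{defi}\label{description}
An irreducible hypersurface $Y\subset\CC^N$ has a {\em description of size $M$} if $N\le M$ and one of the following holds.
\begin{itemize}
\item[(a)] There is a matrix with at most $M$ rows and columns, whose entries are polynomials of degree and complexity at most $M$, and whose rank on $Y$ is smaller than its generic rank on $\CC^N$.
\item[(b)] There is a subscheme of $\CC^N\times\CC^M$, defined by equations of complexity at most $M$, with a generically reduced irreducible component whose projection is a dense subset of $Y$.
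\end{itemize}
\end{defi}

\section{Hecke cubes: forms vanishing on unstable bundles}

\begin{defi}\label{large}
A split cube based at $F$ is {\em simple} if its labels are simple roots. Write $\deg F=-\sum d_i\alpha_i$, and put $d=\sum d_i$ and $\nu=(2g+2)d$. A simple cube is {\em large} if $d_i\ge2g+1$ for all $i$ and every simple root labels at least $d\nu$ points.
\end{defi}

We use the following result of Drinfeld and Simpson \cite{DS}: every $G$-bundle has $B$-reductions for which the degrees of the line bundles attached to the simple roots are all as negative as we please.

\begin{lem}\label{cover}
Let $F'$ be a $G$-bundle with a $B$-reduction, and let $F$ be the associated $T$-bundle. Then $F'$ lies on a simple cube based at $F$.
\end{lem}

\begin{proof}
Let $B^-$ be the opposite Borel subgroup. The given reduction stratifies the flag bundle $F'/B^-$ by the $B$-orbits in $G/B^-$. By \cite{DS} this bundle has a section whose normal bundle $\cN$ satisfies $H^1(X,\cN(-x))=0$ for all $x$. Such sections form a smooth scheme $S$, and the evaluation map $S\times X\to F'/B^-$ is smooth. By a dimension count and generic smoothness, a general section avoids the strata of codimension at least two and meets those of codimension one transversally, say over $x_1,\dots,x_N$.

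The open orbit is $B/T$. So away from the $x_k$ the section reduces our $B$-bundle to $T$, and identifies $F'$ with $F$. Near $x_k$ choose a frame $\epsilon$ of the $B$-bundle and write the section as $\epsilon u(z)B^-$, with $u$ meromorphic and unipotent. Then $\epsilon u$ is a frame of $F$.

The union of the open orbit and the $i$-th orbit of codimension one is $U_i\times\PP^1$, where $U_i$ is the unipotent radical of the $i$-th minimal parabolic subgroup. The identification sends $(u',\varphi)$ to $u'\exp(\varphi e_{\alpha_i})B^-$. Hence, for some $i$, we have $u=u'\exp(\varphi e_{\alpha_i})$ with $u'$ regular, and $\varphi$ has a simple pole by transversality. Thus $u=u''\exp(-te_{\alpha_i}/z)$ with $u''$ regular. The frame $\epsilon u''$ of $F'$ equals $\epsilon u\exp(te_{\alpha_i}/z)$, as required.
\end{proof}

\begin{lem}\label{unstable}
Every $G$-bundle lies on a large cube. Every section of $\cL_G$ vanishes at every unstable bundle.
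\end{lem}

\begin{proof}
The inverse Cartan matrix has positive entries, so \cite{DS} provides reductions with all $d_i\ge2g+1$. Apply Lemma \ref{cover} and add points at which $t_k=0$.

An unstable bundle has a $B$-reduction with some $d_i<0$, obtained by refining a destabilizing reduction to a maximal parabolic subgroup. The cube of Lemma \ref{cover} then has no vertex of degree zero. By Lemma \ref{torus} all sections vanish on it.
\end{proof}

For a split cube define $\rho:H^0(A,\cL_A)\to H^0(C,\cO_C(1))$ by
$$\rho(\vartheta)_I=\vartheta(F_I)\quad\text{if }\deg F_I=0,\qquad\qquad\rho(\vartheta)_I=0\quad\text{otherwise.}$$

\begin{prop}\label{interpolation}
If $C$ is large, then $\rho$ is injective, and its image contains every linear form $\psi$ which vanishes at the unstable points of $C$.
\end{prop}

\begin{proof}
Such a form has $\psi_I=0$ whenever $\deg F_I\ne0$.

\medskip

{\em Step 1: one point at a time.} We claim that $\psi$ has the following property.
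\begin{itemize}
\item[$(*)$] Suppose $\deg F_J=-\alpha_i$. Then the line bundle $x\mapsto\cL_{F_J(\alpha_ix)}$ on $X$ has a section whose value is $\psi_{J\cup\{x\}}$ at each point $x\notin J$ of label $\alpha_i$.
\end{itemize}
By \eqref{top} this line bundle is $\cL_{F_J}\otimes K\otimes F_J^{-\alpha_i}$, which has degree $2g$.

The points $x_k\notin J$ of label $\alpha_i$ span a face of $C$, which is a split cube based at $F_J$. On its affine part, $\psi$ is the linear function $\sum_k\psi_{J\cup\{x_k\}}t_k$. If the coboundary of $t$ in $H^1(X,F_J^{\alpha_i})$ vanishes, then $F_J(t)\cong F_J$ is unstable, so $\psi(t)=0$. The linear function therefore factors through $H^1(X,F_J^{\alpha_i})$, and Serre duality gives $(*)$.

\medskip

{\em Step 2: interpolation on a grid.} Let $\lambda_1,\dots,\lambda_d$ be a list in which each $\alpha_i$ occurs $d_i$ times. Choose disjoint sets $S_1,\dots,S_d$, where $S_l$ consists of $\nu$ points of label $\lambda_l$. Put
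$$j:X^d\longrightarrow A,\qquad (y_l)\mapsto F\Big(\sum\lambda_ly_l\Big),$$
and let $\cN=j^*\cL_A$ and $D_l=\mathrm{pr}_l^{-1}(S_l)$. The values of $\psi$ give a section of $\cN$ over the grid $S_1\times\dots\times S_d$. Let $\Gamma$ be the union of the coordinate curves through the grid points. By $(*)$ the section extends along each of these curves. It thus extends to $\Gamma$, which near a grid point is a union of coordinate axes.

The bundle $\cN^{-1}(\sum D_l)$ is ample. Indeed $j$ factors through $\Jac(X)^d$, where the class of $\cL_A$ is given by the Gram matrix of the $\lambda_l$. This matrix is positive semi-definite of trace $2d$, so it is at most $2d$ times the identity. Hence $2d\sum\mathrm{pr}_l^*\theta-\cN$ is nef on $X^d$. Ampleness follows, since $\theta$ has degree $g$ on $X$ and $\nu>2dg$.

For $P\subset\{1,\dots,d\}$ put $D_P=\sum_{l\in P}D_l$, and let $\cI_p=\sum_{|P|=p}\cO(-D_P)$. Then $\cI_2$ is the ideal of $\Gamma$, and
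$$\cI_p/\cI_{p+1}=\bigoplus_{|P|=p}\cO(-D_P)\big|_{X^P\times\prod_{l\notin P}S_l}.$$
After tensoring with $\cN$, each summand is the inverse of an ample bundle on a smooth projective scheme of dimension $p$. For $p\geq2$ it has no $H^1$, by Kodaira vanishing. So $H^1(X^d,\cI_2\otimes\cN)=0$, and our section extends to $X^d$.

The map $j$ is a product of Abel--Jacobi maps $X^{d_i}\to\Pic^{d_i}(X)$. These are surjective. Their fibers are connected, because a line bundle of degree $d_i\ge2g+1$ is very ample and the monodromy of its divisors is the full symmetric group (\cite{ACGH}, Chapter III, \S1). Hence $j_*\cO=\cO_A$, and the section comes from some $\vartheta\in H^0(A,\cL_A)$.

\medskip

{\em Step 3: the other vertices.} The form $\psi'=\psi-\rho(\vartheta)$ has property $(*)$ and vanishes on the grid. Write a vertex of degree zero as $I=\{y_1,\dots,y_d\}$, with $y_l$ of label $\lambda_l$. We prove $\psi'_I=0$ by induction on the number of $l$ with $y_l\notin S_l$. Take such an $l$ and put $J=I\setminus\{y_l\}$. By induction the section given by $(*)$ vanishes on $S_l\setminus J$. This set has more than $2g$ points, so the section is zero and $\psi'_I=0$. Thus $\psi=\rho(\vartheta)$.

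Finally suppose $\rho(\vartheta)=0$. Then $j^*\vartheta$ vanishes on the grid. As $\nu>2g$, it vanishes identically, by the same argument in one variable at a time. So $\vartheta=0$.
\end{proof}

\section{Lattice theta functions: degeneration to a grid}

In this section $G$ is $E_6$, $E_7$ or $E_8$. The minimal norm of a non-zero vector of $\Lambda^*$ is then $4/3$, $3/2$ or $2$ respectively. We write $\beta=\alpha+\alpha'$ as a sum of two roots, so that $(\alpha,\beta)=(\alpha',\beta)=1$ and $(\alpha,\alpha')=-1$. We put $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$.

\subsection{The tensors $\Phi_c$}

Choose a symplectic basis $\sA_s,\sB_s$ of $H_1(X,\ZZ)$. Let $\omega_s$ be the normalized differentials, $\tau$ the period matrix and $\varepsilon(x,y)$ the prime form (\cite{Fay}, Chapter II). For a function $c:(\Lambda^*/\Lambda)^g\to\CC$ and $z\in(\Lambda\otimes\CC)^g$ put
$$\Theta_c(z)=\sum_{m\in(\Lambda^*)^g}c(m)\,\ee\Big(\frac12\sum_{r,s}\tau_{rs}(m_r,m_s)+\sum_s(m_s,z_s)\Big).$$
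These are all the sections of a line bundle on $A$ in the class of $\cL_A$. We call $c$ {\em normalized} if $c(0)=1$ and $|c|\le1$.

Consider $3n$ distinct points, each carrying a root:
$$x_1,\dots,x_n\ \text{ carry }\beta,\qquad p_1,\dots,p_n\ \text{ carry }-\alpha,\qquad p'_1,\dots,p'_n\ \text{ carry }-\alpha'.$$
List these pairs as $(y_a,\lambda_a)$, and note that $\sum\lambda_a=0$. Choose paths $\gamma_a$ from $p_1$ to the $y_a$, put $z_s=\sum_a\lambda_a\int_{\gamma_a}\omega_s$, and define
\begin{equation}\label{Phi}
\Phi_c=\Theta_c(z)\prod_{a<b}\varepsilon(y_a,y_b)^{(\lambda_a,\lambda_b)}.
\end{equation}
Moving $y_a$ around $\sB_s$ multiplies $\Theta_c(z)$ by $\ee(-\tau_{ss}-(\lambda_a,z_s))$ and multiplies $\varepsilon(y_a,y_b)$ by $\pm\ee(-\frac12\tau_{ss}-\int_{y_b}^{y_a}\omega_s)$, with a sign independent of $b$. Around $\sA_s$ only such a sign occurs. Since $\sum_{b\ne a}(\lambda_a,\lambda_b)=-2$, these factors cancel, and $\Phi_c$ is a single-valued meromorphic $1$-form in each $y_a$.

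Fix the divisor $P=\sum p_i+\sum p'_j$ and local coordinates at its points. As a function of the $x_k$, the expression $\Phi_c$ is symmetric and has at most simple poles along $P$. Thus
$$\Phi_c\in\Sym^nH^0(X,K(P))$$
is a form of degree $n$ in $N=2n+g-1$ variables.

We shall twice use the following consequence of $\sum\lambda_a=0$. For a symmetric bilinear form $Q$ and vectors $w_a$,
\begin{equation}\label{neutral}
\sum_{a<b}(\lambda_a,\lambda_b)\,Q(w_a-w_b,w_a-w_b)=-\sum_{a,b}(\lambda_a,\lambda_b)\,Q(w_a,w_b).
\end{equation}

\subsection{Abelian integrals near the grid}

Let $g\ge(n-1)^2$. Take $n$ vertical lines $V_i$ and $n$ horizontal lines $H_j$ in $\PP^1\times\PP^1$, and identify $g-(n-1)^2$ further pairs of points on $H_1$. This gives a nodal curve $X_0$ of genus $g$. Its dual graph has $N$ edges, namely the edges $ij$, oriented from $V_i$ to $H_j$, and the loops at $H_1$, oriented arbitrarily.

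Let $\cX$ be any smoothing of $X_0$ with smooth total space, over a disc with coordinate $q$. At the node $e$ it has an equation $uv=q$, where $v$ is a coordinate on the initial branch and $u$ on the terminal one. Let $\delta_e\subset X_q$ be the vanishing cycle, oriented counterclockwise in $v$. {\em Marked points} are given by disjoint sections of $\cX$. We let $q$ tend to $0$ with bounded argument, so that paths between marked points can be followed continuously.

Let $\gamma$ be an integral $1$-chain on $X_q$ with boundary at the marked points, and let $\bar\gamma\in\ZZ^N$ count its passages through the necks. On each component $Y\cong\PP^1$ of the normalization of $X_0$, the limit of $\gamma$ has a boundary $\partial_Y\gamma$. This is a divisor of degree zero, with coefficient $\bar\gamma_e$ at the initial point of $e$ and $-\bar\gamma_e$ at the terminal point. Let $R_{\gamma,Y}$ be a rational function with this divisor.

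On $X_0$, a section of the dualizing sheaf with simple poles at the marked points is determined by its residues, and the only constraints are the residue theorems on the components. Hence, for small $q$, there is a unique differential $\omega_\gamma$ with simple poles, residue divisor $\partial\gamma$, and periods $2\pi\sqrt{-1}\,\bar\gamma_e$ along the $\delta_e$. It is holomorphic in $q$, and for $q=0$ it equals $d\log R_{\gamma,Y}$ on $Y$.

We take for the $\sA_s$ the vanishing cycles of the edges outside a spanning tree. The $\bar\sB_s$ are then the corresponding basis of cycles of the graph, and
\begin{equation}\label{thirdkind}
\omega_{\sB_s}=2\pi\sqrt{-1}\,\omega_s,\qquad\qquad
\omega_\gamma=d\log\frac{\varepsilon(\cdot,x)}{\varepsilon(\cdot,y)}\quad\text{for a path $\gamma$ from $y$ to $x$.}
\end{equation}
In both formulas the two sides have the same residues and the same $\sA$-periods.

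\begin{lem}\label{asymptotics}
As $q\to0$ the following hold.
\begin{itemize}
\item[(a)] For a cycle $\gamma$ and a chain $\gamma'$,
$$\exp\int_{\gamma'}\omega_\gamma\ \sim\ \prod_YR_{\gamma,Y}(\partial_Y\gamma').$$
Here each node in $\partial_Y\gamma'$ is replaced by the point $u=\sqrt q$ or $v=\sqrt q$ of its branch. In particular the left side is asymptotic to a non-zero constant times $q^{\bar\gamma\cdot\bar\gamma'}$.
\item[(b)] For a path $\gamma$ between distinct marked points $y$ and $x$, the quantity $q^{\bar\gamma\cdot\bar\gamma}\varepsilon(x,y)^2$ has a finite non-zero limit. If $\gamma$ crosses no neck, the limit is the square of the prime form of $\PP^1$.
\end{itemize}
\end{lem}

\begin{proof}
Near the node $e$ write $\omega_\gamma=\sum_{a,b\geq0}w_{ab}u^av^b\,dv/v$. The period condition says that $\sum w_{aa}q^a=\bar\gamma_e$. So on the fibers
$$\omega_\gamma=\bar\gamma_e\,\frac{dv}v+d\chi,\qquad\chi=\sum_{a\ne b}\frac{w_{ab}}{b-a}u^av^b,$$
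and $\chi$ is holomorphic and vanishes at the node. Modulo $2\pi\sqrt{-1}\,\ZZ$, the integral through the neck from $v=v_0$ to $u=u_0$ is therefore
$$\bar\gamma_e\log\frac{q}{u_0v_0}+\chi(u_0,0)-\chi(0,v_0)+o(1).$$
Up to $o(1)$ this is the integral of the limit form from $v_0$ to $\sqrt q$ on one branch, plus its integral from $\sqrt q$ to $u_0$ on the other. Away from the necks the form converges uniformly. This proves (a).

By \eqref{thirdkind} we have, in local coordinates,
$$-\varepsilon(x,y)^{-2}=\lim_{x'\to x,\ y'\to y}\ \frac{\exp\int_{y'}^{x'}\omega_\gamma}{(x'-x)(y'-y)},$$
where the integral follows $\gamma$. After its polar part is subtracted, $\omega_\gamma$ converges uniformly near $x$ and near $y$. So the same computation applies to this regularized integral, and gives (b).
\end{proof}

\subsection{The limit of $\Phi_c$}

Choose marked points $p_i$ on $V_i$ and $p'_j$ on $H_j$. On each component use a coordinate $\zeta$ for which this point is $\infty$. Let $a_{ij}$ be the coordinate of the node $ij$ on $H_j$. Let $\kappa_{ij}\neq0$ be the product of the derivatives $d\zeta/du$ and $d\zeta/dv$ on the two branches at this node.

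For small $q$, including $q=0$, the space $H^0(X_q,K(P))$ has a basis $(\phi_e)$ dual to the periods $-\frac1{2\pi\sqrt{-1}}\int_{\delta_e}$. We say that $\phi_e$ lies in {\em column $j$} if $e$ ends at $H_j$. For $q=0$ the forms of column $j$ are linearly independent on $H_j$, the other forms vanish there, and $\phi_{ij}=d\zeta/(\zeta-a_{ij})$ on $H_j$. We regard $\Phi_c$ as a polynomial in the $\phi_e$.

\begin{prop}\label{limit}
Let $c$ be normalized, and let it depend on $q$ in any way. Then $q^{-n}\Phi_c$ is bounded as $q\to0$, and each of its limit points is a non-zero multiple of $\per_n(\kappa_{ij}\phi_{ij})$.
\end{prop}

\begin{proof}
We evaluate $\Phi_c$ at further marked points $x_1,\dots,x_n$.

\medskip

{\em Step 1: the size of the terms.} To an index $m$ attach
$$\mu=\sum_a\lambda_a\otimes\bar\gamma_a+\sum_sm_s\otimes\bar\sB_s\ \in(\Lambda^*)^N .$$
As $m$ varies, $\mu$ runs once through the $\Lambda^*$-valued $1$-chains of the graph whose boundary at each vertex is the sum of the $\lambda_a$ on that component. Write $\Phi_c=\sum c(m)T_\mu$ accordingly.

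By Lemma \ref{asymptotics}, up to bounded errors,
$$\log|\ee(\tau_{rs})|=\bar\sB_r\cdot\bar\sB_s\log|q|,\qquad
\log\Big|\ee\Big(\int_{\gamma_a}\omega_s\Big)\Big|=\bar\sB_s\cdot\bar\gamma_a\log|q|,$$
$$\log|\varepsilon(y_a,y_b)|=-\tfrac12|\bar\gamma_a-\bar\gamma_b|^2\log|q|.$$
Put $|\mu|^2=\sum_e|\mu_e|^2$. Using \eqref{neutral} we obtain
\begin{equation}\label{size}
\log|T_\mu|=\tfrac12|\mu|^2\log|q|+O(1+|\mu|^2),
\end{equation}
with a constant independent of $\mu$ and $q$.

If $H_j$ carries $r$ of the points $x_k$, then $\sum_i\mu_{ij}=r\beta-\alpha'$. This vector has norm $2r^2-2r+2\geq2$. Two non-zero entries $\mu_{ij}$ would already contribute at least $8/3$ to $|\mu|^2$. Hence
$$\sum_i|\mu_{ij}|^2\ge2,$$
and equality requires that $r\le1$ and that exactly one entry be non-zero. It follows that $|\mu|^2\ge2n$. By \eqref{size}, the terms with $|\mu|^2>2n$ contribute $o(q^n)$ in total, uniformly in $c$.

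So the value of $q^{-n}\Phi_c$ is bounded, and it tends to zero if two of the $x_k$ lie on the same $H_j$. A tensor on $X_0$ is determined by finitely many such values, so the polynomial $q^{-n}\Phi_c$ is bounded. A limit point vanishes on $H_j\times H_j\times X_0^{n-2}$ for each $j$, so none of its monomials has two factors from the same column. It is therefore linear in each of the $n$ columns, and is determined by its restriction to $H_1\times\dots\times H_n$.

From now on let $x_j\in H_j$ for all $j$. All row and column sums of $(\mu_{ij})$ are then equal to $\alpha$. So the chains with $|\mu|^2=2n$ are exactly the $\alpha\otimes\Pi_\pi$, where $\pi\in S_n$ and $\Pi_\pi$ is the sum of the edges $(\pi(j),j)$. Their indices $m$ lie in $\Lambda^g$, so that $c(m)=1$. Denote these terms by $T_\pi$.

\medskip

{\em Step 2: the term $T_{\mathrm{id}}$.} Join $p'_j$ to $x_j$ by a path crossing no neck, and regard $T_{\mathrm{id}}\,\varepsilon(x_j,p'_j)^2$ as a function of $x_j$. By \eqref{thirdkind} its logarithmic derivative is $\omega_\gamma$ for a chain $\gamma$ with
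$$\bar\gamma=(\beta,\alpha)\Pi_{\mathrm{id}}=\Pi_{\mathrm{id}},\qquad\partial\gamma=2\sum_{k\ne j}x_k-P+2p'_j .$$
Thus $\partial_{H_j}\gamma=[\infty]-[a_{jj}]$, and $\omega_\gamma$ tends to $-d\log(\zeta-a_{jj})$ on $H_j$. By Lemma \ref{asymptotics}(b), $\varepsilon(x_j,p'_j)^{-2}$ tends to a non-zero multiple of $d\zeta$. Writing $\zeta_j=\zeta(x_j)$, we get
\begin{equation}\label{Tid}
q^{-n}T_{\mathrm{id}}\ \sim\ k(q)\prod_j\frac{d\zeta_j}{\zeta_j-a_{jj}} .
\end{equation}
Here $k(q)$ does not depend on the $x_j$, and by \eqref{size} it is bounded away from $0$ and $\infty$.

\medskip

{\em Step 3: the signs.} Let $m$ be the index of $T_{\mathrm{id}}$. Let $\gamma$ be the integral combination of the $\sB_s$ with $\bar\gamma=\Pi_\pi-\Pi_{\mathrm{id}}$. Since $(\alpha,\alpha)=2$, the definition of $\Theta_c$ gives the exact formula
$$\frac{T_\pi}{T_{\mathrm{id}}}=\exp\int_{\gamma'}\omega_\gamma,\qquad
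\gamma'=\gamma+\sum_s(\alpha,m_s)\sB_s+\sum_a(\alpha,\lambda_a)\gamma_a .$$
We have $\bar\gamma'=\Pi_\pi+\Pi_{\mathrm{id}}$ and $\partial\gamma'=\sum_j(x_j+p'_j)-2\sum_ip_i$. Apply Lemma \ref{asymptotics}(a). Components whose index is fixed by $\pi$ contribute $1$. On any other component, let $a$ be the node used by $\Pi_{\mathrm{id}}$ and $b$ the node used by $\Pi_\pi$. Let $a+\epsilon_a$ and $b+\epsilon_b$ be the displaced points.

On $H_j$ we have $R=(\zeta-a)/(\zeta-b)$ and $\partial_{H_j}\gamma'=[\zeta_j]+[\infty]-[a]-[b]$. The contribution is
$$\frac{R(\zeta_j)}{R(a+\epsilon_a)R(b+\epsilon_b)}\ \sim\ -\frac{\epsilon_b}{\epsilon_a}\cdot\frac{\zeta_j-a}{\zeta_j-b}.$$
On $V_i$ we have $R=(\zeta-b)/(\zeta-a)$ and $\partial_{V_i}\gamma'=[a]+[b]-2[\infty]$. The contribution is
$$R(a+\epsilon_a)R(b+\epsilon_b)\ \sim\ -\frac{\epsilon_b}{\epsilon_a}.$$
There are equally many components of the two kinds, so the signs cancel. The product of the two displacements at the node $ij$ is asymptotic to $\kappa_{ij}q$. Hence
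$$\frac{T_\pi}{T_{\mathrm{id}}}\ \longrightarrow\ \prod_j\frac{\kappa_{\pi(j),j}}{\kappa_{jj}}\cdot\frac{\zeta_j-a_{jj}}{\zeta_j-a_{\pi(j),j}}.$$
Multiplying by \eqref{Tid} and summing over $\pi$ gives the proposition.
\end{proof}

\section{Proof of Theorem 1}

\subsection{Proof of part (i)}
The first assertion is in Lemma \ref{unstable}. By Lemma \ref{torus}, a section $\sigma$ of $\cL_G$ pulls back to $\rho(\sigma|_A)$ on any split cube. If $\sigma|_A=0$, then $\sigma$ vanishes on all split cubes, hence at every bundle. As the stack is reduced, $\sigma=0$. So the restriction map
\begin{equation}\label{restriction}
H^0(\cM_X(G),\cL_G)\longrightarrow H^0(A,\cL_A)
\end{equation}
is injective. By \eqref{verlinde} and Lemma \ref{torus} it is bijective.

Now let $C$ be large. By Proposition \ref{interpolation}, pull-back to $C$ is injective, and its image contains every form vanishing at the unstable points. Lemma \ref{unstable} gives the opposite inclusion.

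\subsection{Proof of part (ii)}
For $E_8$ the space in part (i) has dimension one, which is the first assertion. A bundle on $\Delta$ lies on a large cube, and hence in the span of the unstable points of that cube. Conversely, on any Hecke cube the equation of $\Delta$ is a linear form vanishing at the unstable points, so it vanishes on their span.

\section{Proof of Theorem 2}

We first identify the forms $f_{\sigma,F}$ with the tensors of section 4.

\begin{lem}\label{compare}
Let $X$ be smooth, with a symplectic basis and a divisor $P$ as in section 4.1, and let $\sigma\ne0$. There are a normalized $c$ and a $T$-bundle $F$ of degree $-n\beta$ such that, if $\Phi_c\ne0$, the forms $f_{\sigma,F}$ and $\Phi_c$ agree up to a linear change of coordinates.
\end{lem}

\begin{proof}
By \eqref{restriction} we have $\sigma|_A\neq0$. Ample line bundles in the same class are translates of each other. So the divisor of $\sigma|_A$ is $\xi+\mathrm{div}\,\Theta_c$ for some $\xi\in A$ and $c\ne0$. For $m'\in(\Lambda^*)^g$, the function $\Theta_c(z+\tau m')$ is a nowhere vanishing multiple of $\Theta_{c'}(z)$, where $c'(m)=c(m-m')$. After changing $\xi$ and scaling $c$, we may therefore assume that $c$ is normalized. Put
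$$F=\xi\Big(-\alpha\sum p_i-\alpha'\sum p'_j\Big).$$

The polarization of $f_{\sigma,F}$ is a symmetric section of $(K\otimes F^{-\beta})^{\boxtimes n}$ on $X^n$. By \eqref{top}, away from the diagonals it is a constant multiple of the value of $\sigma$ at $F(\beta\sum x_k)=\xi+z$. So there it has the same divisor as the symmetric section $\Phi_c$ of $K(P)^{\boxtimes n}$. The two divisors differ by a multiple of the sum of the diagonals. Both have degree $2g-2+2n$ on a coordinate curve, so they are equal. Restricting to a coordinate curve gives $F^{-\beta}\cong\cO(P)$, and under this isomorphism the two sections are proportional.
\end{proof}

\subsection{Proof of part (i)}
Take a family of smooth curves over an irreducible variety $S$ which surjects onto the moduli space of curves of genus $g$. The line bundle $\cL_G$ exists in families, and its spaces of sections form a vector bundle on $S$ (\cite{F2}, \cite{F3}). The condition $f_{\sigma,F}\in\cK$ is closed in $(X,[\sigma],F)$, and the $T$-bundles of degree $-n\beta$ form a smooth family over $S$ with connected fibers. So the pairs $(X,[\sigma])$ with $f_{\sigma,F}\in\cK$ for {\em all} $F$ form a closed subset of a projective bundle over $S$. Its image in $S$ is closed, and we must show that it is not all of $S$.

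Otherwise every smooth fiber $X_q$ of the family of section 4.2 carries such a section $\sigma_q$. Let $c=c(q)$ be given by Lemma \ref{compare}. By Proposition \ref{limit}, $\Phi_c\neq0$ for small $q$, so $q^{-n}\Phi_c\in\cK$. Passing to a limit point and rescaling the variables gives $\per_n\in\cK$, a contradiction.

\subsection{Proof of part (ii)}
Now $\Lambda^*=\Lambda$, so there is a single normalized $c$, which we omit. Take the pencil of curves of bidegree $(n,n)$ spanned by the grid $X_0$ and a general curve. Its total space $\cX\subset\PP^1\times\PP^1\times\PP^1$ is the blow-up of the $2n^2$ base points, so it is smooth. Let $\mathrm{pr}:\cX\to\PP^1$ be the projection, with coordinate $q$ on the base. The singular fibers other than $X_0$ are irreducible with one node. Choosing one base point on each line of the grid gives the sections $p_i$ and $p'_j$.

Let $\omega$ be the relative dualizing sheaf and $\cW=\mathrm{pr}_*\omega(P)$. We claim that $\Phi\otimes(\omega_1\wedge\dots\wedge\omega_g)^4$ defines a global section of
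\begin{equation}\label{bundle}
\Sym^n\cW\otimes(\det\mathrm{pr}_*\omega)^4\otimes\bigotimes_{p\in P}p^*\omega .
\end{equation}

Consider a change of symplectic basis with automorphy matrix $C\tau+D$, and put $Q=(C\tau+D)^{-1}C$. Since $\Lambda$ is even and unimodular of rank $8$, the theta transformation formula multiplies $\Theta(z)$ by
$$\det(C\tau+D)^4\,\ee\Big(\frac12\sum Q_{rs}(z_r,z_s)\Big).$$
It multiplies $\varepsilon(x,y)$ by $\ee(\frac12\sum Q_{rs}\int_y^x\omega_r\int_y^x\omega_s)$. The exponentials cancel in \eqref{Phi} by \eqref{neutral}, while $\omega_1\wedge\dots\wedge\omega_g$ is divided by $\det(C\tau+D)$. So the section is well defined and holomorphic over the smooth fibers.

It is bounded near $q=0$ by Proposition \ref{limit}. Near a one-nodal fiber, take the vanishing cycle as $\sA_1$ and use paths which do not cross it. By \cite{Fay}, Chapter III, the $\omega_s$ extend to a frame of $\mathrm{pr}_*\omega$, the vector $z$ converges, and the prime forms have non-zero limits. Moreover $\mathrm{Im}\,\tau_{11}\to+\infty$, the other periods converge, and $(\tau_{rs})_{r,s>1}$ tends to the period matrix of the normalization. So the section is bounded there too, and the claim follows.

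By adjunction $\omega=\cO(n-2,n-2,1)|_{\cX}$. Hence $\mathrm{pr}_*\omega=\cO(1)^g$ and $p^*\omega=\cO(1)$, and the residue sequence gives $\cW=\cO(1)^g\oplus\cO^{2n-1}$. Thus \eqref{bundle} is a sum of line bundles of degree at most
$$n+4g+2n<4n^2 .$$
In the corresponding frames over the affine line, our section is a polynomial $\widehat\Phi(q)$ of degree less than $4n^2$, with values in the forms of degree $n$ in $n^2$ variables. By Proposition \ref{limit}, its lowest term is $q^n$ times a form equivalent to $\per_n$.

By Lagrange interpolation, this coefficient is a linear combination of the values of $\widehat\Phi$ at any $4n^2$ distinct points. Choose points where $X_q$ is smooth and $\widehat\Phi(q)\ne0$. By Lemma \ref{compare} each of these values is a form $f_{\sigma,F}$.

\section{Proof of Theorem 3}

The next lemma uses the standard Newton iteration for factors of polynomials, as in \cite{Ka} and \cite{Bu}.

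\begin{lem}\label{newton}
Let $\psi$ be an irreducible polynomial of degree $d\le M$ whose zero set $Y\subset\CC^N$ has a description of size $M\geq2$. Then $L(\psi)\le M^{O(1)}$.
\end{lem}

\begin{proof}
In case (a) of Definition \ref{description}, $\psi$ divides a non-zero minor. This minor has degree at most $M^2$ and complexity $M^{O(1)}$, so Kaltofen's theorem applies.

In case (b), the given component has a dense open subset on which the scheme is smooth and projects submersively to the smooth locus of $Y$. A general line meets $Y$ transversally at $d$ points of the image of this subset. Choose affine coordinates $(x,y)\in\CC^{N-1}\times\CC$ in which the line is $x=0$. Up to a scalar,
$$\psi=\prod_{i=1}^d(y-\varphi_i(x))$$
with power series $\varphi_i$.

Fix $i$ and a point $(0,u_0)$ of the open subset above $(0,\varphi_i(0))$. Here $u=(y,w)\in\CC^{M+1}$ collects $y$ and the auxiliary variables. Select equations of the scheme whose differentials form a basis of the conormal space at this point. Add general affine-linear equations through the point to reach a system $h(x,u)=0$ of $M+1$ equations. Its germ of solutions maps isomorphically to the germ of $Y$, so $J=\partial h/\partial u\,(0,u_0)$ is invertible. The iteration
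$$u_{r+1}=u_r-J^{-1}h(x,u_r)$$
gives the solution modulo $(x)^{r+1}$ after $r$ steps, and each step costs $O(M^2)$ operations. We thus obtain polynomials $\tilde\varphi_i\equiv\varphi_i$ modulo $(x)^{d+1}$, of complexity $M^{O(1)}$. Finally $\psi$ is the part of degree at most $d$ of $\prod(y-\tilde\varphi_i)$.
\end{proof}

Let $f=f_{\sigma,F}$ be non-zero, and let $C$ be a split cube with affine part $H^1(X,F^\beta)$. Let $C'$ be obtained from $C$ by adding points, and suppose that the components of $\{\sigma=0\}$ through its origin have descriptions of size $M$. In particular $N\le\dim C'\le M$.

On the affine part of $C'$, the section $\sigma$ is a polynomial of degree at most $M$. Write it as $h_1h_2$, where $h_2(0)\ne0$ and all irreducible factors of $h_1$ vanish at $0$. By Lemma \ref{newton}, $L(h_1)\le M^{O(1)}$. The restriction of $h_2$ to $C$ divides the homogeneous polynomial $f$ and does not vanish at $0$, so it is constant. Hence
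\begin{equation}\label{small}
L(f)\le M^{O(1)}.
\end{equation}
This holds in any linear coordinates, because a change of coordinates costs at most $2N^2$ operations.

For part (i), take for $f$ a form of largest complexity among those of Theorem 2(ii). Then $L(\per_n)\le4n^2(L(f)+2)$, and \eqref{small} gives the result.

For part (ii), let $\cK$ be the set of forms $f$ with $\bL(f\circ\ell)<\bL(\per_n)$ for all $\ell\in\GL_N$. It is closed and $\GL_N$-stable, it contains $0$, and it does not contain $\per_n$. By Theorem 2(i), for general $X$ and every $\sigma\neq0$ there are $F$ and $\ell$ with $\bL(\per_n)\le\bL(f_{\sigma,F}\circ\ell)$. Again \eqref{small} gives the result.

\section{Further remarks}

\subsection{The scope of Theorem 3}

\subsubsection{Brill--Noether loci} Let $V$ be a representation of $G$ and $W$ a vector bundle on $X$. On a cube, sections of $F(t)(V)\otimes W$ are meromorphic sections of $F(V)\otimes W$, with poles of order less than $\dim V$ at the $x_k$, subject to linear conditions which are polynomial in the $t_k$. So a jump of $h^0$ is a description of type (a). Its size is polynomial in $N$, $\dim V$, the rank of $W$ and $h^0(F(V)\otimes W)$. Since arbitrary constants are allowed, $W$ may depend on $X$ in any way.

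\subsubsection{General points of $\Delta$} By Serre duality, the classes $e_\beta/z$ at varying points and in varying frames span $H^1(X,\mathrm{ad}\,F)$. So in Theorem 3(i) we may take $C'$ of dimension $O(g)$ and smooth over $\cM_X(E_8)$ at the origin. The theorem therefore also covers descriptions which are valid only at general points of $\Delta$, or which have extra components. It says nothing against constructions of exponential size, such as Theorem 1 or sums over all theta-characteristics.

\subsection{The groups $\SL(9)$ and $\Spin(16)$}

Let $H\to E_8$ be one of these two homomorphisms, and choose $\beta$ among the roots of $H$. Then $-n\beta$ lies in the root lattice $\Lambda_H$, and $\Jac(X)\otimes\Lambda_H\to A$ is surjective. So $F$, and with it the cube of Theorem 3(i), lifts to $\cM_X(H)$. Consequently Theorem 3(i) holds for the invariant divisors of \cite{BP}, section 7.1, which are the pull-backs of $\Delta$. Unless $\mathrm{VP}=\mathrm{VNP}$ they have no description of polynomial size, although other members of the same linear systems are determinantal or Pfaffian. Theorem 1(ii) describes them through the associated $E_8$-bundle.

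\subsection{Other groups and levels}

For every simply laced $G$, Theorem 1(i) shows that the base locus of $|\cL_G|$ is cut out on a large cube by the linear span of the unstable points. In types $A$ and $D$ the weight lattice has non-zero vectors of norm at most $1$, and Step 1 of Proposition \ref{limit} fails, as it must. We do not know whether Theorem 2 extends to $F_4$ at level one, or to $E_8$ at the levels $2,\dots,29$, below the level $30$ of the Pfaffian of the adjoint bundle.

\end{document}
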